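# Optimal energy decay for large weak solutions of the compressible Navier–Stokes equations in unbounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Lions–Feireisl weak solutions of the barotropic Navier–Stokes equations in $\mathbb R^2$, $\mathbb R^3$ and exterior domains, with positive density at infinity. The data have arbitrary finite energy, and the density may vanish or be unbounded. We prove that the energy of every weak solution tends to zero in time average. For solutions that satisfy the strong energy inequality, or are limits of periodic solutions that do, the energy itself tends to zero. In $\mathbb R^2$, $\mathbb R^3$ and three-dimensional exterior domains, we characterize their algebraic decay by a negative Besov norm of the data and show that the rates are optimal. The proof adapts the method of Sohinger and Strain for the Boltzmann equation to solutions that are neither small nor regular.

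## 1. Introduction

### 1.1. The problem

Let $d\in\{2,3\}$ and $\Omega=\mathbb R^d\setminus K$. Here $K$ is either empty or the closure of a bounded smooth open set, and $\Omega$ is connected. We study

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla(\rho^\gamma/\gamma)=\operatorname{div}\mathbb S(u),
\tag{1.1}
$$

with $u=0$ on $\partial\Omega$ and $(\rho,u)\to(1,0)$ at infinity. We assume

$$
\mathbb S(u)=\mu\nabla u+(\mu+\lambda)(\operatorname{div}u)I,\qquad \mu>0,\qquad \mu+\lambda\ge0,\qquad \gamma>d/2 .
$$

Put $\nu=2\mu+\lambda$ and $\mathcal Au=\operatorname{div}\mathbb S(u)$. Any positive far-field density and any pressure $A\rho^\gamma$ reduce to (1.1) by a change of units. We always extend $(\rho,u)$ by $(1,0)$ on $K$.

The energy and the dissipation are

$$
E=\int\tfrac12\rho|u|^2+H(\rho)\,dx,\qquad H(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)},\qquad D=\int\mathbb S(u):\nabla u\,dx .
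$$

The data $(\rho_0,m_0)$ satisfy $\rho_0\ge0$, $m_0=0$ where $\rho_0=0$, and
$$E_0=\int |m_0|^2/(2\rho_0)+H(\rho_0)\,dx<\infty .$$

Does $E(t)$ tend to zero, and how fast? For incompressible flow this is Leray's question. Its quantitative answer is due to Schonbek [Sc] and Wiegner [W], and to Borchers and Miyakawa [BM] in exterior domains. We answer it for the compressible weak solutions of Lions [L] and Feireisl–Novotný–Petzeltová [FNP].

### 1.2. Previous results

*Small solutions.* Matsumura and Nishida [MN] proved $E\lesssim t^{-3/2}$ for small, smooth, integrable perturbations in $\mathbb R^3$. Kobayashi and Shibata [KS] treated exterior domains, and Hoff and Zumbrun [HZ] identified the asymptotic profile. Negative Sobolev and Besov norms were used by Guo–Wang [GW] and Xin–Xu [XX]. Brandolese, Shou, Xu and Zhang [BSXZ] proved that the Besov condition is also necessary, for small solutions in critical spaces. Hu and Wu [HW] allow discontinuous data of small energy. Ni, Wang and Zhang [NWZ] allow a large $L^2$ norm but need smallness in $\dot H^{1/2-\delta}\cap\dot H^3$.

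*Large smooth solutions.* He, Huang and Wang [HHW] obtained the optimal rates in $\mathbb R^3$ for data in $L^p\cap H^2$. They assume a global smooth solution with $\sup_t\|\rho(t)\|_{C^\alpha}<\infty$, together with $\inf\rho_0>0$ and $\mu>\lambda/2$.

*Large weak solutions.* Convergence without a rate is known for finite mass, or under a Poincaré inequality [FP, NS1]. In bounded domains, exponential decay was proved by Fang–Zi–Zhang [FZZ] for bounded density and by Peng–Shi–Wu [PSW] in general. Song–Xiong [SX] give a recent uniform version with large potential forces.

To our knowledge, neither a decay rate nor the convergence $E(t)\to0$ was known for large weak solutions in the setting of §1.1.

### 1.3. Results

Let $X$ be $\mathbb R^d$ or a large torus $\mathbb T_L=\mathbb R^d/L\mathbb Z^d$ containing $K$. A **weak solution** on $X$ is a pair $\rho\ge0$, $u\in L^2_{\rm loc}([0,\infty);H^1(X))$, equal to $(1,0)$ on $K$, with the following properties.

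- **(W1)** $E(t)+\int_0^tD\le E_0$ for a.e. $t$.
- **(W2)** The continuity equation holds in $X$, and the momentum equation in $X\setminus K$, in the sense of distributions with initial data $(\rho_0,m_0)$.
- **(W3)** For every $\beta\in C^1[0,\infty)$ that is constant for large $\rho$,
$$\partial_t\beta(\rho)+\operatorname{div}(\beta(\rho)u)+(\rho\beta'(\rho)-\beta(\rho))\operatorname{div}u=0\quad\text{in }\mathcal D'((0,\infty)\times X).$$

The *strong energy inequality* is

$$
E'+D\le0\quad\text{in }\mathcal D'(0,\infty).\tag{1.2}
$$

A weak solution on $\mathbb R^d$ is **admissible** if one of the following holds.

1. It satisfies (1.2).
2. $(\rho,\rho u,\nabla u)$ is the weak $L^1_{\rm loc}$ limit of $(\rho_n,\rho_nu_n,\nabla u_n)$. Here $L_n\to\infty$, and $(\rho_n,u_n)$ is a weak solution on $\mathbb T_{L_n}$ satisfying (1.2), whose data are the restriction of $(\rho_0,m_0)$ to $(-L_n/2,L_n/2)^d$.

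The standard existence theory produces an admissible solution for all finite energy data. The construction of [FNP, F], which is the same in a periodic cell as in a bounded domain, gives solutions with (1.2) on $\mathbb T_L$. The compactness argument for expanding domains ([L, Ch. 7], [NS2, Ch. 7]) gives the limit. No proof below uses these facts.

We include the second alternative because we do not know whether (1.2) survives the limit when the mass is infinite; see [DF] for finite mass. Wiegner's theorem has a similar pair of alternatives.

Define

$$
U=(a,m)=(\rho-1,\rho u),\qquad Z=(z,\sqrt\rho\,u),\qquad z=\operatorname{sgn}(a)\sqrt{2H(\rho)} .
$$

Then $E=\frac12\|Z\|_2^2$, whereas $U$ belongs only to $L^1+L^2$.

Fix a smooth radial function $\chi$ with $0\le\chi\le1$, $\chi=1$ on $|\xi|\le1$ and $\chi=0$ on $|\xi|\ge2$. Let $P_r$ be the Fourier multiplier $\chi(\xi/r)$, and set

$$
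[U]_\sigma=\sup_{0<r\le1}r^{-\sigma}\|P_rU\|_2,\qquad
\sigma_*=\begin{cases}d/2+1,&K=\emptyset,\\ d/2,&K\ne\emptyset.\end{cases}
$$

For $\sigma>0$, $[U]_\sigma$ is the low-frequency part of the $\dot B^{-\sigma}_{2,\infty}$ norm. Let $S(t)$ be the whole-space solution operator of

$$
\partial_ta+\operatorname{div}m=0,\qquad\partial_tm+\nabla a=\mathcal Am .
$$

All pointwise statements and limits in time are understood outside a null set of times.

**Theorem 1 (decay).** Every weak solution on $\mathbb R^d$ satisfies $\frac1t\int_{t/2}^tE\to0$ as $t\to\infty$. Every admissible solution satisfies $E(t)\to0$.

In the next two theorems, $\Omega$ is $\mathbb R^2$, $\mathbb R^3$ or a three-dimensional exterior domain, and the solution is admissible.

**Theorem 2 (rates).** For $0<\sigma\le\sigma_*$, the following are equivalent:

- (a) $[U_0]_\sigma<\infty$;
- (b) $E(t)+\int_t^\infty D\le C(1+t)^{-\sigma}$ for some $C$.

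If (a) holds, then also $[U(t)]_\sigma\le C$. The constant depends only on $E_0$, $[U_0]_\sigma$, $\sigma$, $\gamma$, $\mu$, $\lambda$ and $\Omega$.

In particular, $U_0\in L^p$ with $1\le p<2$ gives $E(t)\le C(1+t)^{-d(1/p-1/2)}$.

**Theorem 3 (profile and optimality).**

(i) If $0<\sigma<\sigma_*$ and $[U_0]_\sigma<\infty$, then for some $\eta>0$,
$$\|Z(t)-S(t)P_1U_0\|_2=O(t^{-\sigma/2-\eta}).$$

(ii) Let $U_0\in L^1$ and $(M,Q)=\int U_0\,dx$. If $\Omega=\mathbb R^d$, then
$$
\lim_{t\to\infty}t^{d/2}E(t)=\frac{M^2+|Q|^2/d}{2(4\pi\nu)^{d/2}}+\frac{(d-1)|Q|^2}{2d\,(8\pi\mu)^{d/2}} .
$$
If $\Omega$ is an exterior domain and $M\ne0$, then $E(t)\approx t^{-3/2}$ for large $t$.

(iii) If $\Omega=\mathbb R^d$, $U_0\ne0$ and $\|P_rU_0\|_2=o(r^{d/2+1})$ as $r\to0$, then $E(t)\approx t^{-d/2-1}$ for large $t$.

Part (iii) shows that the range of $\sigma$ cannot be enlarged in the whole space. Unlike the incompressible case [MS], no nonzero data of this kind escape the lower bound. In planar exterior domains we prove only Theorem 1.

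### 1.4. Method

Sohinger and Strain [SS] obtain optimal decay for small smooth solutions of the Boltzmann equation in three steps.

1. An interaction functional recovers dissipation for the undamped unknowns at frequencies above $t^{-1/2}$.
2. The lower frequencies are controlled in $\dot B^{-\sigma}_{2,\infty}$. This norm can be propagated without smallness, which is difficult for $L^1$.
3. The exponent is improved in finitely many steps. A gain of one power of frequency in the nonlinearity extends the range to $d/2+1$.

We follow this scheme, combined with the Fourier splitting and Duhamel estimates of [Sc, W].

The obstacle is the first step, since the density of a weak solution has no derivatives and $U$ need not lie in $L^2$. The main new estimate is Proposition 5. It uses the interaction functional $\int m\cdot\nabla\Delta^{-1}(I-P_r)b(\rho)$, a frequency-truncated form of Lions's pressure multiplier [L]; compare [FZZ, PSW] in bounded domains. The bounded function $b$ is chosen so that the nonlinear part of the pressure has a favourable sign. The other nonlinear terms are absorbed using the smallness of $r$, with no smallness of the solution.

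## 2. Preliminaries

In §§2–4, $(\rho,u)$ is any weak solution on $X$ with initial energy at most $E_0$, and $0<r\le1$. On a torus we assume $r\ge1/L$ and $L\ge L_0$, with $L_0$ large. Implicit constants and $L_0$ depend only on $d,\gamma,\mu,\lambda,K,E_0$ and the Lebesgue exponents. In particular, the constants do not depend on $r$, $t$ or $L$.

We write $\hat f(\xi)=\int_Xe^{-ix\cdot\xi}f\,dx$. Uniformly in $L$, for $p_1\le p_2$,

$$
\|P_rf\|_{p_2}\lesssim r^{d(1/p_1-1/p_2)}\|f\|_{p_1},\qquad
\|P_rf\|_2\lesssim r^{d/2}\sup_{|\xi|\le2r}|\hat f(\xi)| .\tag{2.1}
$$

### 2.1. Consequences of finite energy

Put

$$
\Pi=\frac{\rho^\gamma-1}\gamma=a+(\gamma-1)H,\qquad b=\frac{\Pi}{1+|\Pi|},\qquad B=\{|a|>1/2\}.
$$

Note that $\Pi-b=|\Pi|b$. Outside $B$ we have $H\approx a^2$ and $|\Pi|\approx|b|\approx|a|$, and each of $\Pi,b,z$ equals $a+O(a^2)$. On $B$ we have $H\approx|\Pi|\approx1+\rho^\gamma$ and $|b|\approx1$. Hence

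$$
\begin{gathered}
b^2+(\sqrt\rho-1)^2+|\Pi-b|+|z-a|+(1+\rho^\gamma)1_B\lesssim H,\\
|z-b|^2\lesssim(\Pi-b)b,\qquad |a|\lesssim(1+\rho)|b| .
\end{gathered}\tag{2.2}
$$

Since $m-\sqrt\rho u=(\sqrt\rho-1)\sqrt\rho u$, it follows that $\|Z-U\|_1\lesssim E$. Therefore

$$
\|P_r(Z-U)\|_2\lesssim r^{d/2}E,\qquad\|P_rU\|_2\lesssim E^{1/2}.\tag{2.3}
$$

In the same way $U_0\in L^1+L^2$. So on $\mathbb R^d$ we have $\|P_rU_0\|_2\to0$ as $r\to0$.

Let $\alpha=\min(\gamma,2)$, and let primes denote conjugate exponents. Fix a finite $q>2\alpha'$, with $q=6$ if $d=3$. This is possible because $\gamma>d/2$. Define $k$ by

$$
\frac1\alpha+\frac2q+\frac1k=1 .
$$

Then $q>4$ and $2<k<\infty$. Write $\|f\|_*=\|f\|_4+\|f\|_q$, so that $\|f\|_*\lesssim\|f\|_{H^1}$.

By (2.2), $\|\rho1_B\|_\alpha+\|b\|_{L^2\cap L^k}+|B|\lesssim1$. Since $\rho\le\frac32+\rho1_B$, Hölder's inequality gives

$$
\int(1+\rho)|f|^2|g|\lesssim\|f\|_*^2\,\|g\|_{L^2\cap L^k}.\tag{2.4}
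$$

**Lemma 4.** We have

$$
\|u\|_*^2+\|(\sqrt\rho-1)u\|_2^2\lesssim rE+r^{-2}D,\qquad
\|au\|_1\lesssim E+D,\qquad
\int|m||f|\lesssim E^{1/2}\|f\|_{H^1}.
$$

*Proof.* Apply (2.1) to $P_ru$, noting that $d(1-2/p)\ge1$ for $p\ge4$. Apply the Sobolev inequality to $(I-P_r)u$. This gives

$$
\|u\|_*^2\lesssim r\|u\|_2^2+r^{-2}\|\nabla u\|_2^2 .\tag{2.5}
$$

Also $\|u\|_2^2\le4E+|B|^{1/2}\|u\|_4^2$. Using (2.5) with a small fixed $r_0$, and taking $L_0\ge1/r_0$, we obtain $\|u\|_2^2\lesssim E+D$. Inserting this into (2.5) bounds $\|u\|_*^2$ as claimed.

Next, $(\sqrt\rho-1)^2\le|a|\lesssim(1+\rho)|b|$, so (2.4) gives $\|(\sqrt\rho-1)u\|_2\lesssim\|u\|_*$.

The second estimate follows from $au=(\sqrt\rho-1)(\sqrt\rho u+u)$. For the third, use $\int|m||f|\le\|\sqrt\rho u\|_2\|\sqrt\rho f\|_2$ and (2.4) with $g=1_B$. ∎

### 2.2. A boundary corrector

Suppose $K\neq\emptyset$. Fix $R$ with $K\subset\{|x|<R\}$, take $L_0>2R$, and put $G=\{|x|<R\}\setminus K$. This is a bounded, connected, smooth domain. Choose $\zeta\in C_c^\infty(|x|<R)$ equal to $1$ near $K$.

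We use the Bogovskii operator $\mathcal B$ of $G$, applied after subtracting the mean, and extend its values by zero. For $1<p<\infty$ it has the following properties [FN, Theorem 10.11].

- **(B1)** $\mathcal B:L^p(G)\to W^{1,p}_0(G)$ is linear and bounded, and $\operatorname{div}\mathcal Bg=g-|G|^{-1}\int_Gg$ in $G$.
- **(B2)** $\mathcal B$ maps mean-zero functions in $C_c^\infty(G)$ into $C_c^\infty(G)$.
- **(B3)** $\|\mathcal B\operatorname{div}f\|_p\lesssim\|f\|_p$ if $f\in L^2\cap L^p(G)$, $\operatorname{div}f\in L^2(G)$ and $f\cdot n=0$ on $\partial G$.

Define $\mathcal C\phi=\zeta\phi-\mathcal B\operatorname{div}(\zeta\phi)$. This field equals $\phi$ on $K$ and vanishes for $|x|\ge R$. It satisfies

$$
\|\mathcal C\phi\|_{W^{1,p}}\lesssim\|\phi\|_{W^{1,p}(|x|<R)},\qquad
\operatorname{div}\mathcal C\phi=-\frac1{|G|}\int_K\operatorname{div}\phi\quad\text{in }G.\tag{2.6}
$$

Since $u=0$ on $K$, the Poincaré–Sobolev inequality gives $\|u\|_{L^q(G)}^2\lesssim D$. Together with (2.2), this yields

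$$
\|\rho|u|^2\|_{L^{k'}(G)}\lesssim D,\qquad\|\Pi\|_{L^1(G)}\lesssim E^{1/2}.\tag{2.7}
$$

If $K=\emptyset$, we put $\zeta=0$ and $\mathcal C=0$, and omit all terms involving $G$.

Let $\mathcal V$ be the set of fields $\phi\in H^1\cap W^{1,k}\cap L^\infty(X)$ with $\phi=0$ on $K$ and $\operatorname{div}\phi\in L^\infty$. Each $\phi\in\mathcal V$ is a limit in $H^1\cap W^{1,k}$ of fields in $C_c^\infty(X\setminus K)$ with uniformly bounded divergence.

To see this for $(1-\zeta)\phi$, cut off and mollify. For $\zeta\phi$, choose $\psi_j\in C_c^\infty(G)$ converging to $\zeta\phi$ in $W^{1,k}$. Choose also uniformly bounded, mean-zero $g_j\in C_c^\infty(G)$ converging to $\operatorname{div}(\zeta\phi)$ in $L^k$. Then $\psi_j+\mathcal B(g_j-\operatorname{div}\psi_j)$ is the required sequence.

Now $m\in L^\infty_tH^{-1}$, $\rho|u|^2\in L^1_{t,\rm loc}(L^2+L^{k'})$ and $\Pi\in L^\infty_t(L^1+L^2)$. It follows that elements of $\mathcal V$ are valid spatial test functions for the momentum equation and for its mollifications in time.

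### 2.3. The linearized flow

Let $\hat S(t)=\hat S(t,\xi)$, $t\in\mathbb R$, be the symbol of $S(t)$. Its generator is a polynomial in $\xi$ and is $O(|\xi|)$ for $|\xi|\le2$. The linear energy identity gives

$$
-2\nu|\xi|^2|\hat S(t)y|^2\le\frac d{dt}|\hat S(t)y|^2\le0 .\tag{2.8}
$$

Thus $|\hat S(t)|\le1$ for $t\ge0$. Moreover, if $|\xi|\le2$ and $0\le|\xi|^2\tau\le8$, then

$$
|\hat S(-\tau)|\lesssim1,\qquad|\hat S(-\tau)-I|\lesssim\min(1,|\xi|\tau).\tag{2.9}
$$

Write $y=(y_0,y_\parallel,y_\perp)$, splitting the momentum along $\xi$ and orthogonally to it. On $y_\perp$, the flow is multiplication by $e^{-\mu|\xi|^2t}$. On $(y_0,y_\parallel)$, for small $\xi\neq0$, it equals

$$
e^{-\nu|\xi|^2t/2}\Big(\cos(\omega t)I+\frac{\sin\omega t}{\omega}\begin{pmatrix}\nu|\xi|^2/2&-i|\xi|\\-i|\xi|&-\nu|\xi|^2/2\end{pmatrix}\Big),\qquad\omega^2=|\xi|^2-\frac{\nu^2|\xi|^4}4 .
$$

The bracket is a unitary matrix up to $O(|\xi|)$. Hence, as $\xi\to0$ and uniformly in $t\ge0$,

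$$
|\hat S(t)y|^2=(1+O(|\xi|))\,e^{-\nu|\xi|^2t}(|y_0|^2+|y_\parallel|^2)+e^{-2\mu|\xi|^2t}|y_\perp|^2 .\tag{2.10}
$$

For every $\xi\ne0$, all eigenvalues of the generator have negative real part. By (2.10) and compactness, there is $c>0$ such that

$$
|\hat S(t,\xi)|\lesssim e^{-c|\xi|^2t}\qquad(|\xi|\le2,\ t\ge0).\tag{2.11}
$$

## 3. High frequencies

**Proposition 5.** Let $0\le s<t$ and $h=t-s$. Suppose that $E\le\bar E$ a.e. on $(s,t)$ and that $\int_s^tD\le\delta r^2h$. Then

$$
\frac1h\int_s^t\|Z-P_rU\|_2^2\,d\tau\lesssim\Big(r+\frac1{rh}\Big)\bar E+\delta+\sqrt{\delta\bar E}.
$$

*Proof.* **Step 1: the multiplier.** Let $T=\nabla\Delta^{-1}(I-P_r)$ and $\mathcal T=T-\mathcal CT$. Mikhlin's theorem, with transference on the torus, gives for $1<p<\infty$

$$
r\|Tg\|_p+\|\nabla Tg\|_p\lesssim\|g\|_p,\qquad\|T\operatorname{div}f\|_p\lesssim\|f\|_p .
$$

The field $\mathcal Tg$ vanishes on $K$. By (2.6),

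$$
\|\mathcal Tg\|_{W^{1,p}}+\|\mathcal CTg\|_{W^{1,p}}\lesssim r^{-1}\|g\|_p .\tag{3.1}
$$

We also have

$$
\|\mathcal T\operatorname{div}f\|_p\lesssim\|f\|_p\quad\text{if } f\in L^2\cap L^p(X),\ \operatorname{div}f\in L^2(X),\ f=0\text{ on }K.\tag{3.2}
$$

Indeed, $v=T\operatorname{div}f$ satisfies

$$
\operatorname{div}(\zeta v)=\operatorname{div}(\zeta f)+\nabla\zeta\cdot(v-f)-\zeta P_r\operatorname{div}f .
$$

The field $\zeta f$ vanishes outside $G$ and has divergence in $L^2(X)$. Its normal trace on $\partial G$ is therefore zero, and (B3) applies to the first term. The other two terms are bounded in $L^p$ by $C\|f\|_p$, so (B1) applies to them. This proves (3.2).

**Step 2: the interaction functional.** The function $b(\rho)$ is $C^1$, increasing and bounded, and $\rho b'(\rho)$ is bounded. Truncating $b'$ and using dominated convergence, we see that (W3) holds for $b$:

$$
\partial_tb=-\operatorname{div}(bu)-g,\qquad g=(\rho b'-b)\operatorname{div}u,\qquad\|g\|_2\lesssim D^{1/2}.
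$$

Put $\phi=\mathcal Tb$. Since $b=0$ on $K$, (2.6) gives

$$
\operatorname{div}\phi=(I-P_r)b-\frac{1_G}{|G|}\int_KP_rb\qquad\text{in }X\setminus K.\tag{3.3}
$$

In particular, $\operatorname{div}\phi\in L^\infty_t(L^2\cap L^\infty)$.

Let a subscript $\epsilon$ denote convolution in time with a nonnegative mollifier. By (3.1) and (3.3), $\phi_\epsilon(\tau)\in\mathcal V$. Also $\operatorname{div}(bu)_\epsilon=-\partial_tb_\epsilon-g_\epsilon\in L^2$, so (3.2) applies to $(bu)_\epsilon$. Testing the mollified momentum equation with $\phi_\epsilon$ gives

$$
\begin{aligned}
\int\Pi_\epsilon\operatorname{div}\phi_\epsilon={}&\frac d{d\tau}\int m_\epsilon\cdot\phi_\epsilon+\int m_\epsilon\cdot\mathcal Tg_\epsilon+\int\mathbb S(u_\epsilon):\nabla\phi_\epsilon\\
&+\int m_\epsilon\cdot\mathcal T\operatorname{div}(bu)_\epsilon-\int(\rho u\otimes u)_\epsilon:\nabla\phi_\epsilon .
\end{aligned}\tag{3.4}
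$$

For the first three terms on the right, we use $\|\mathbb S(u)\|_2\lesssim D^{1/2}$ and

$$
\|m\|_{H^{-1}}\lesssim E^{1/2},\qquad\|\phi\|_{H^1}\lesssim r^{-1}E^{1/2},\qquad\|\mathcal Tg\|_{H^1}\lesssim r^{-1}D^{1/2}.
$$

For the fourth, define $w$ by $1/w=1/q+1/k$, so that $1/w'=1/\alpha+1/q$. We use (3.2) and

$$
\|m\|_{L^4+L^{w'}}\lesssim\|u\|_*,\qquad\|bu\|_{L^{4/3}\cap L^w}\lesssim\|u\|_* .
$$

For the fifth, we write $\phi=Tb-\mathcal CTb$ and use

$$
\begin{gathered}
\|\rho|u|^2\|_{L^2+L^{k'}}\lesssim\|u\|_*^2,\qquad\|\nabla Tb\|_{L^2\cap L^k}\lesssim1,\\
\|\rho|u|^2\|_{L^{k'}(G)}\lesssim D,\qquad\|\nabla\mathcal CTb\|_k\lesssim r^{-1}.
\end{gathered}
$$

By Minkowski's inequality, the mollified quantities obey the same bounds with mollified right-hand sides.

Multiply (3.4) by $\vartheta\in C_c^\infty(s,t)$, where $0\le\vartheta\le1$ and $\|\vartheta'\|_1\le2$, and integrate in time. Let $\epsilon\to0$ and then $\vartheta\uparrow1$. The left side converges because $\Pi\in L^\infty_t(L^1+L^2)$ and $\operatorname{div}\phi\in L^\infty_t(L^2\cap L^\infty)$. Using Lemma 4 for $\|u\|_*^2$, we obtain

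$$
\int_s^t\!\!\int\Pi\operatorname{div}\phi\le Cr^{-1}\bar E+C\int_s^t\big(rE+r^{-2}D+r^{-1}\sqrt{ED}\big).\tag{3.5}
$$

**Step 3: coercivity.** By (3.3),

$$
\int\Pi\operatorname{div}\phi=\int(\Pi-b)b+\int b(I-P_r)b+O\Big(\|P_rb\|_\infty\big(\|\Pi-b\|_1+\|\Pi\|_{L^1(G)}\big)\Big).
$$

Since $\|P_rb\|_\infty\lesssim r^{d/2}E^{1/2}$, the error is $O(rE)$. Using (2.2) and $(1-\chi)^2\le1-\chi$, we get

$$
\|z-b\|_2^2+\|(I-P_r)b\|_2^2\le C\int\Pi\operatorname{div}\phi+C'rE .\tag{3.6}
$$

Finally,

$$
Z-P_rU=(I-P_r)(b,u)+(I-P_r)\big(z-b,(\sqrt\rho-1)u\big)+P_r(Z-U).
$$

We estimate these terms by (3.6), Lemma 4, (2.3) and $\|(I-P_r)u\|_2^2\lesssim r^{-2}D$. The result is

$$
\|Z-P_rU\|_2^2\le C\int\Pi\operatorname{div}\phi+C'(rE+r^{-2}D).
$$

Average over $(s,t)$ and apply (3.5) and the Cauchy–Schwarz inequality. ∎

## 4. Low frequencies

Let $N=\rho u\otimes u+(\gamma-1)H(\rho)I$. Then $\|N\|_1\approx\int\operatorname{tr}N\approx E$.

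**Lemma 6.** For a.e. $t$ and for $|\xi|\le2$,

$$
\hat U(t)=\hat S(t)\hat U_0+\int_0^t\hat S(t-\tau)F(\tau)\,d\tau+(0,\ell(t))-\hat S(t)(0,\ell(0)).\tag{4.1}
$$

If $K=\emptyset$, then $\ell=0$ and

$$
F=(0,-i\hat N\xi)+O\big(|\xi|^2(E+D)\big).\tag{4.2}
$$

If $K\ne\emptyset$, then $|\ell(t)|\lesssim E(t)^{1/2}$, $|\ell(0)|\lesssim1$, and

$$
F=\big(0,O(D+D^{1/2})\big)+O\big(|\xi|E^{1/2}\big).\tag{4.3}
$$

*Proof.* Define compactly supported distributions by

$$
\langle\mathfrak m,\phi\rangle=\int m\cdot\mathcal C\phi,\qquad
\langle\mathfrak f,\phi\rangle=\int_G\big(\rho u\otimes u+\Pi I-\mathbb S(u)\big):\nabla\mathcal C\phi .
$$

If $\phi$ is a Schwartz field, or a smooth periodic field on the torus, then $\phi-\mathcal C\phi\in\mathcal V$. Test the momentum equation with this field and use $u=m-au$. On all of $X$ we obtain

$$
\partial_ta+\operatorname{div}m=0,\qquad
\partial_t(m-\mathfrak m)+\nabla a-\mathcal Am=-\operatorname{div}N-\mathcal A(au)-\mathfrak f .
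$$

Thus $U-(0,\mathfrak m)$ solves the linearized system with source

$$
\big(-\operatorname{div}\mathfrak m,\ \mathcal A\mathfrak m-\operatorname{div}N-\mathcal A(au)-\mathfrak f\big).
$$

Let $F$ be the Fourier transform of this source, and let $\ell=\hat{\mathfrak m}$. Duhamel's formula in $L^2(|\xi|\le2)$ is then (4.1). Lemma 4 gives (4.2).

For $K\ne\emptyset$, apply (2.6) to $\phi=e^{-ix\cdot\xi}e_j$. It gives $\|\mathcal C\phi\|_{W^{1,k}}\lesssim1$, and $|\operatorname{div}\mathcal C\phi|\lesssim|\xi|$ in $G$. By Lemma 4 and (2.7),

$$
|\hat{\mathfrak m}|\lesssim E^{1/2},\qquad|\hat{\mathfrak f}|\lesssim D+D^{1/2}+|\xi|E^{1/2}.
$$

The first bound also holds for the initial data. Since $E\lesssim E^{1/2}$, (4.3) follows. ∎

A **majorant** of a solution is a nonincreasing function $\mathcal E:(0,\infty)\to[0,E_0]$ such that $E\le\mathcal E$ a.e. and $\int_t^\infty D\le\mathcal E(t)$ for all $t$. The constant $E_0$ is always a majorant. Given a majorant, define for $t\ge1$

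$$
\Psi(t)=t^{-\sigma_*/2}J(t),\qquad
J(t)=\begin{cases}1+\int_0^t\mathcal E(\tau)\,d\tau,&K=\emptyset,\\[2pt]
1+\int_0^t\sqrt{\mathcal E(\tau)/\tau}\,d\tau,&K\ne\emptyset.\end{cases}
$$

In all cases $\Psi\lesssim1$.

**Corollary 7.** Let $t\ge1$ and $\kappa=r\sqrt t$. At every time $\tau\le t$ where the conclusions of Lemma 6 hold,

$$
\|P_rU(\tau)-S(\tau)P_rU_0\|_2\lesssim\kappa^{\sigma_*}(1+\kappa)\Psi(t).\tag{4.4}
$$

*Proof.* If $K=\emptyset$, Lemma 6 gives $|\hat U(\tau)-\hat S(\tau)\hat U_0|\lesssim rJ(t)$ on $|\xi|\le2r$.

If $K\ne\emptyset$, it bounds the same quantity by a constant times
$$1+\int_0^tD^{1/2}+r\int_0^tE^{1/2}.$$
The last term is at most $\kappa J(t)$. For the middle term, note that for every $s>0$,

$$
\int_s^{2s}D^{1/2}\le\sqrt{s\,\mathcal E(s)}\lesssim\int_{s/2}^s\sqrt{\mathcal E(\tau)/\tau}\,d\tau .
$$

Summing over $s=2^{-j}t$, $j\ge1$, gives $\int_0^tD^{1/2}\lesssim J(t)$.

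In both cases (2.1) now gives (4.4). ∎

## 5. A closed inequality for the energy

**Proposition 8.** Every admissible solution has a majorant $\mathcal E$ with the following property. Let $0<s<t$, $t\ge1$ and $0<r\le1$, and put

$$
h=t-s,\qquad\kappa=r\sqrt t,\qquad\delta=\frac{\mathcal E(s)-\mathcal E(t)}{r^2h}.
$$

Then

$$
\begin{aligned}
\sqrt{2\mathcal E(t)}\le{}&\|S(s)P_rU_0\|_2+C\kappa^{\sigma_*}(1+\kappa)\Psi(t)\\
&+C\Big[\Big(r+\frac1{rh}\Big)\mathcal E(s)+\delta+\sqrt{\delta\,\mathcal E(s)}\Big]^{1/2}.
\end{aligned}\tag{5.1}
$$

*Proof.* First consider a solution on $X$ that satisfies (1.2). Then $E$ has a representative $\mathcal E$ with $\mathcal E(t)+\int_s^tD\le\mathcal E(s)$ for all $0<s<t$. This representative is a majorant. By monotonicity and the triangle inequality,

$$
\sqrt{2\mathcal E(t)}\le\Big(\frac1h\int_s^t\|Z\|_2^2\Big)^{1/2}
\le\operatorname*{ess\,sup}_{s<\tau<t}\|P_rU(\tau)\|_2+\Big(\frac1h\int_s^t\|Z-P_rU\|_2^2\Big)^{1/2}.
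$$

Corollary 7, the contractivity of $S$ and Proposition 5 give (5.1).

Now consider a limit of periodic solutions with data $U_{0,n}$. For fixed $r$ and large $n$, their energies $\mathcal E_n\le E_0$ satisfy (5.1), with constants independent of $n$. By Helly's theorem, a subsequence converges at every $t>0$ to a nonincreasing function $\mathcal E$.

The energy density is nonnegative, convex and lower semicontinuous in $(\rho,m)$. The dissipation density has the same properties in $\nabla u$. Hence $\int_IE\le\int_I\mathcal E$ for every bounded interval $I$, and $\int_t^\infty D\le\mathcal E(t)$. So $\mathcal E$ is a majorant. By dominated convergence, $\Psi_n(t)\to\Psi(t)$.

It remains to check that

$$
\|S(s)P_rU_{0,n}\|_{L^2(\mathbb T_{L_n})}\to\|S(s)P_rU_0\|_{L^2(\mathbb R^d)} .
$$

The operators $S(s)P_r:L^1+L^2\to L^2$ are bounded uniformly in $n$. By density, it suffices to treat $U_0\in C_c^\infty$. In that case, for large $n$, the function on the left is the periodization of the Schwartz function $S(s)P_rU_0$, and the norms converge. Thus (5.1) passes to the limit. ∎

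Take $s=t/2$ and $r=\kappa/\sqrt t$ in (5.1). Square, and use $\sqrt{\delta\mathcal E}\le\varepsilon\mathcal E+\delta/\varepsilon$. For $\kappa>0$, $0<\varepsilon\le1$ and $t\ge\max(1,\kappa^2)$, we obtain

$$
\begin{aligned}
\mathcal E(t)\lesssim{}&\|P_{\kappa/\sqrt t}\,U_0\|_2^2+\kappa^{2\sigma_*}(1+\kappa)^2\Psi(t)^2\\
&+\Big(\varepsilon+\frac{\kappa+\kappa^{-1}}{\sqrt t}\Big)\mathcal E(t/2)+\frac{\mathcal E(t/2)-\mathcal E(t)}{\varepsilon\kappa^2}.
\end{aligned}\tag{5.2}
$$

The implicit constant is independent of $\kappa$ and $\varepsilon$.

## 6. Proofs of Theorems 1 and 2

From now on $X=\mathbb R^d$.

### Proof of Theorem 1

For an arbitrary weak solution, use the majorant $E_0$. Fix $0<\kappa\le1$ and put $r=\kappa/\sqrt t$. Apply Proposition 5 on $(t/2,t)$ with $\bar E=E_0$ and $\delta=2\kappa^{-2}\int_{t/2}^tD$, which tends to zero. Together with (4.4), this gives

$$
\limsup_{t\to\infty}\frac1t\int_{t/2}^tE\lesssim\kappa^{2\sigma_*}.
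$$

Let $\kappa\to0$.

For an admissible solution, take $\mathcal E$ from Proposition 8. It has a limit $\mathcal E(\infty)$, so $\mathcal E(t/2)-\mathcal E(t)\to0$. Then (5.2) gives $\mathcal E(\infty)\lesssim\kappa^{2\sigma_*}+\varepsilon$ for all $\kappa,\varepsilon\in(0,1]$. Hence $\mathcal E(\infty)=0$. ∎

### An exponent calculation

We now exclude planar exterior domains. Suppose a majorant satisfies $\mathcal E\lesssim(1+t)^{-\beta}$ with $\beta\ge0$. Direct integration gives

$$
\Psi(t)^2\lesssim t^{-\Gamma(\beta)}.\tag{6.1}
$$

Here $\Gamma(\beta)=\sigma_*$ for $\beta>1$. For $\beta<1$,

$$
\Gamma(\beta)=\begin{cases}2\beta,&\Omega=\mathbb R^2,\\2\beta+\frac12,&\Omega=\mathbb R^3,\\ \beta+\frac12,&\Omega\text{ exterior}.\end{cases}
$$

To avoid logarithms, we set $\Gamma(1)=\Gamma(3/4)>1$. Then $\Gamma(\beta)>\beta$ for $0<\beta<\sigma_*$, and $\Gamma(\sigma_*)=\sigma_*$.

### Proof of Theorem 2

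**(a) implies (b).** Constants may now depend also on $\sigma$ and $[U_0]_\sigma$. Take $\mathcal E$ from Proposition 8. In (5.2), choose $\varepsilon$ small, then $\kappa$ large, then $t_0$ large. This gives

$$
\mathcal E(t)\le\tfrac1{16}\mathcal E(t/2)+C_1t^{-\sigma}+C_1\Psi(t)^2\qquad(t\ge t_0).\tag{6.2}
$$

Suppose $\mathcal E\lesssim(1+t)^{-\beta}$, and put $\tilde\beta=\min(\sigma,\Gamma(\beta))$. We have $2^{\tilde\beta}\le2^{5/2}<8$. By (6.1) and (6.2), the function $y(t)=t^{\tilde\beta}\mathcal E(t)$ therefore satisfies $y(t)\le\frac12y(t/2)+C$ for $t\ge t_0$. Hence $y$ is bounded, and the exponent $\beta$ improves to $\tilde\beta$.

This iteration reaches $\sigma$ in finitely many steps. When $d=3$ it can start from $\beta=0$. When $d=2$ it can start from any $\beta>0$.

It remains to find a positive starting exponent in $\mathbb R^2$. There $\Psi(t)=t^{-1}(1+\int_0^t\mathcal E)$, which tends to zero by the proof of Theorem 1.

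This convergence is uniform for given bounds on $E_0$ and $[U_0]_\sigma$. To see this, choose $\kappa$ and $\varepsilon$ small in (5.2), and then $t_*$ large. The first three terms are then as small as we wish for all $t\ge t_*$. Among the times $t=2t_*,\dots,2^nt_*$, one has $\mathcal E(t/2)-\mathcal E(t)\le E_0/n$. For large $n$ the last term is also small at that time. By monotonicity, $\mathcal E(2^nt_*)$ is small.

Choose $t_1\ge t_0$ such that $C_1\Psi\le1/8$ on $[t_1,\infty)$. Put $\beta=\min(\sigma,1/2)$ and, for $t_2>t_1$,

$$
A=\sup_{0<t\le t_2}t^\beta\mathcal E(t)<\infty .
$$

For $1\le t\le t_2$ we have $t^\beta\Psi(t)\le1+2A$. So (6.2) gives

$$
A\le\max\Big\{t_1^\beta E_0,\ \tfrac12A+C_1+\tfrac18(1+2A)\Big\}.
$$

Thus $A$ is bounded independently of $t_2$, and the iteration can start.

In all cases we have proved $\mathcal E\lesssim(1+t)^{-\sigma}$, which gives (b).

**Propagation of the Besov norm.** By (6.1), $\Psi(t)\lesssim t^{-\sigma/2}$. Fix $\tau$ and let $t=\max(1,\tau)$. If $\kappa=r\sqrt t\le1$, then (4.4) gives

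$$
\|P_rU(\tau)\|_2\lesssim r^\sigma+\kappa^\sigma t^{-\sigma/2}=2r^\sigma .
$$

If $\kappa>1$, then (2.3) gives $\|P_rU(\tau)\|_2\lesssim t^{-\sigma/2}\le r^\sigma$. Hence $[U(\tau)]_\sigma\lesssim1$.

**(b) implies (a).** Under (b), the function $\min\{E_0,C(1+t)^{-\sigma}\}$ is a majorant. For this majorant, $\Psi\lesssim t^{-\sigma/2}$ by (6.1). Given $r\le1$, choose a nonexceptional time $t\in[r^{-2},2r^{-2}]$. By (2.9), (4.4) and (2.3),

$$
\|P_rU_0\|_2\lesssim\|S(t)P_rU_0\|_2\lesssim E(t)^{1/2}+\Psi(t)\lesssim r^\sigma .
$$

This is (a). ∎

## 7. Proof of Theorem 3

### The profile: part (i)

Put $V(t)=S(t)P_1U_0$. By (2.11) and a dyadic decomposition as in [SS], for $j=0,1$ and $t\ge1$,

$$
\|\nabla^jV(t)\|_2\lesssim\sum_{l\ge0}2^{-l(\sigma+j)}e^{-c4^{-l}t}\lesssim t^{-(\sigma+j)/2}.\tag{7.1}
$$

Take $\mathcal E$ from Proposition 8. We know that $\mathcal E\lesssim(1+t)^{-\sigma}$ and that $\Gamma(\sigma)>\sigma$. We can therefore choose $\theta\in(0,1/4]$ so small that $\kappa=t^\theta$ satisfies

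$$
\kappa^{\sigma_*+1}\Psi(t)\lesssim\kappa^{-1}t^{-\sigma/2}.
$$

Put $r=\kappa/\sqrt t$, $h=t/\kappa$ and $s=t-h$. Then

$$
r\le\kappa^{-1},\qquad (rh)^{-1}\le\kappa^{-1},\qquad r^2h=\kappa .
$$

For large $t$ we have $s\ge t/2$ and $r\le1/2$, so $P_rP_1=P_r$. Now (5.1) gives

$$
\|Z(t)\|_2\le\|V(s)\|_2+C\kappa^{-1/4}t^{-\sigma/2}.
$$

By (2.8) and (7.1),

$$
\|V(s)\|_2^2-\|V(t)\|_2^2\lesssim\int_s^t\|\nabla V\|_2^2\lesssim\kappa^{-1}t^{-\sigma}.
$$

Consequently,

$$
\|Z(t)\|_2^2-\|V(t)\|_2^2\le C\kappa^{-1/4}t^{-\sigma}.\tag{7.2}
$$

Next, (2.3) and (4.4) give $\|P_r(Z-V)(t)\|_2\lesssim\kappa^{-1}t^{-\sigma/2}$. Also

$$\|(I-P_r)V(t)\|_2\le r^{-1}\|\nabla V(t)\|_2\lesssim\kappa^{-1}t^{-\sigma/2}.$$

Hence, at time $t$,

$$
|\langle Z-V,V\rangle|\le\|P_r(Z-V)\|_2\|V\|_2+\|Z-V\|_2\|(I-P_r)V\|_2\lesssim\kappa^{-1}t^{-\sigma}.
$$

Combining this with (7.2),

$$
\|Z-V\|_2^2=\|Z\|_2^2-\|V\|_2^2-2\langle Z-V,V\rangle\lesssim t^{-\sigma-\theta/4}.
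$$

This proves (i) with $\eta=\theta/8$.

### Part (ii) in the whole space

Apply (i) with $\sigma=d/2<\sigma_*$. It gives $E(t)=\frac12\|V(t)\|_2^2+o(t^{-d/2})$.

The function $\hat U_0$ is bounded and continuous, and $\hat U_0(0)=(M,Q)$. Use Plancherel's theorem, rescale $\xi$ by $t^{-1/2}$, and apply (2.10). Dominated convergence, justified by (2.11), gives

$$
t^{d/2}\|V(t)\|_2^2\to(2\pi)^{-d}\int\Big[e^{-\nu|\xi|^2}(M^2+|Q_\parallel|^2)+e^{-2\mu|\xi|^2}|Q_\perp|^2\Big]d\xi .
$$

The spherical mean of $|Q_\parallel|^2$ is $|Q|^2/d$. Evaluating the Gaussian integrals gives the stated limit.

### The remaining lower bounds

The upper bounds in the remaining statements follow from Theorem 2 with $\sigma=\sigma_*$.

For the lower bounds, let $t\ge1$ and $r=t^{-1/2}$, and put $Y(t,\xi)=\hat S(-t)\hat U(t)$ on $|\xi|\le r$. By (2.9) and (2.3),

$$
\|Y(t)\|_{L^2(|\xi|\le r)}\lesssim E(t)^{1/2}.\tag{7.3}
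$$

By (4.1),

$$
Y=\hat U_0+\int_0^t\hat S(-\tau)F(\tau)\,d\tau+\hat S(-t)(0,\ell(t))-(0,\ell(0)).\tag{7.4}
$$

All the $o(\cdot)$ terms below are uniform on $|\xi|\le t^{-1/2}$ as $t\to\infty$.

**Part (ii) in an exterior domain.** Here $\mathcal E\lesssim(1+t)^{-3/2}$. The proof of Corollary 7 shows that $D+D^{1/2}\in L^1(0,\infty)$. Also $\ell(t)\to0$ and $|\xi|\int_0^tE^{1/2}\lesssim t^{-1/4}$.

By (4.3) and (2.9), the density component $Y_0$ of (7.4) satisfies

$$
|Y_0-\hat a_0|\lesssim\int_0^\infty\min(1,r\tau)\,(D+D^{1/2})\,d\tau+o(1)=o(1).
$$

Thus $Y_0=M+o(1)$. Since $M\neq0$, (7.3) gives $E(t)\gtrsim M^2t^{-3/2}$ for large $t$.

**Part (iii).** Since $\sigma_*>1$, we have $E\in L^1(0,\infty)$. So the matrix

$$
\mathsf N=\int_0^\infty\!\!\int N\,dx\,d\tau
$$

is well defined. Its trace is comparable to $\int_0^\infty E$. This is positive, because $E=0$ a.e. would force $U_0=0$ by (W2). Hence $\mathsf N\ne0$.

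By (4.2), (2.9) and dominated convergence in $(\tau,x)$,

$$
\int_0^t\hat S(-\tau)F(\tau)\,d\tau=(0,-i\mathsf N\xi)+o(|\xi|).
$$

By hypothesis, $\|\hat U_0\|_{L^2(|\xi|\le r)}=o(r^{d/2+1})$. So (7.3) and (7.4) give

$$
E(t)^{1/2}\gtrsim|\mathsf N|\,r^{d/2+1}
$$

for large $t$. This is the claimed lower bound. ∎
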